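\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notations*}{Notations}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{c_{\mathrm g}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Soliton resolution for the Camassa--Holm equation on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the Camassa--Holm equation on the half-line $x\ge0$ for large, nonhomogeneous, decaying data. The velocity $u(0,t)$ is prescribed and may change sign infinitely often. The momentum $m=u-u_{xx}$ is prescribed at the boundary only while the fluid enters. If the data have finite energy and satisfy $m+1\ge0$, then the solution is global and, uniformly in $x$ together with its slope, resolves into solitons with distinct speeds.

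Earlier asymptotic results for this problem assume that the unknown boundary values decay rapidly. We assume nothing about them. The inflow--outflow balance of $\sqrt{m+1}$ shows that the Neumann value is square integrable, and a conservation law for the Weyl function shows that the radiation moves with its group velocity.
\end{abstract}

\maketitle

\section{Introduction}

The Camassa--Holm (CH) equation
\begin{equation}\label{CH}
u_t-u_{txx}+2\omega u_x+3uu_x=2u_xu_{xx}+uu_{xxx}
\end{equation}
describes unidirectional waves in shallow water \cite{CH}. We take $\omega>0$ and scale it to $1$. With $m=u-u_{xx}$ and $w=m+1$, the equation reads
\begin{equation}\label{CHw}
w_t+uw_x+2u_xw=0,
\end{equation}
which is the compatibility condition of the Lax pair
\begin{equation}\label{Lax}
\psi_{xx}=\Big(\frac14-\lambda w\Big)\psi,\qquad
\psi_t=-(u+p)\psi_x+\frac{u_x}{2}\psi,\qquad p=\frac1{2\lambda}.
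\end{equation}
If $w\ge0$, then $r=\sqrt w$ is a conserved density:
\begin{equation}\label{rlaw}
r_t+(ur)_x=0.
\end{equation}
For each $c>2$ there is a soliton $\varphi_c(x-ct)$, where $\varphi_c$ is the smooth, even, positive, decaying solution of
\begin{equation}\label{soliton}
(c-\varphi)(\varphi')^2=\varphi^2(c-2-\varphi).
\end{equation}
It satisfies $|\varphi_c'|\le\varphi_c\le\varphi_c(0)=c-2$.

On the line, rapidly decaying solutions with $w>0$ split into solitons and dispersive waves \cite{BKST}. For the case $\omega=0$, see \cite{ET}.

Much less is known on the half-line. The unified transform method of Fokas \cite{F02} expresses the solution through a Riemann--Hilbert problem, but its data involve boundary values that cannot be prescribed. Boutet de Monvel and Shepelsky carried out this construction for \eqref{CH} in \cite{BS08} and derived long-time asymptotics in \cite{BS09}. Their results are conditional: a global solution is assumed to exist, $u(0,t)$ has one sign, and the traces of $u$, $u_x$ and $u_{xx}$ are assumed to decay. Proving such decay is a basic difficulty of the method; see \cite{AK} for the defocusing nonlinear Schr\"odinger equation. By other methods, Escher and Yin \cite{EY} treated homogeneous boundary conditions for CH. On an interval with nonhomogeneous conditions, Perrollaz \cite{P} proved local existence and Noisette \cite{N} proved uniqueness. To our knowledge, the long-time behavior of \eqref{CH} on the half-line has not been derived from assumptions on general prescribed data alone.

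Our starting point is the work of Karpenko, Shepelsky and Tylevna \cite{KST} on the short-wave limit of \eqref{CH}. They use the transport of $\sqrt{m+1}$ to classify the boundary as inflow or outflow according to the sign of $u(0,t)$. They then show that the momentum leaving the domain is not needed to describe the solution. For the CH equation we turn this observation into an estimate. In the balance law for $(\sqrt{m+1}-1)^2$, the inflow is given, and all the unknown boundary values enter with a dissipative sign.

Accordingly, we consider \eqref{CHw} for $x>0$, $t>0$ with
\begin{equation}\label{data}
w(x,0)=w_0(x),\qquad u(0,t)=v(t),\qquad w(0,t)=w_b(t)\ \text{ when }v(t)>0.
\end{equation}
Here $u(\cdot,t)$ is the bounded solution of $u-u_{xx}=w-1$ with the given boundary value. Throughout the paper we assume:
\begin{enumerate}[(H1)]
\item $w_0\ge0$ and $w_0-1\in L^2\cap L^\infty(0,\infty)$;
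\item $v\in C[0,\infty)\cap L^2(0,\infty)$ and $v(t)\to0$ as $t\to\infty$;
\item $w_b\ge0$, $w_b\in L^\infty_{\rm loc}[0,\infty)$, and $\int_0^\infty v^+(\sqrt{w_b}-1)^2\dd t<\infty$.
\end{enumerate}
There is no smallness condition, no spatial weight, and no condition on the sign of $v$.

Our main result, Theorem \ref{thm:main}, states that the problem has a unique global solution with
\[
u(x,t)\sim\sum_j\varphi_{c_j}\big(x-x_j(t)\big),\qquad x_j(t)=c_jt+o(t),\qquad c_1>c_2>\dots>2,
\]
uniformly on the whole half-line as $t\to\infty$. The speeds are determined by the limits of the Dirichlet eigenvalues of the first equation in \eqref{Lax}. In particular, the unknown Neumann value $u_x(0,t)$ tends to zero.

The proof uses no Riemann--Hilbert problem, and it borrows several known ideas. Studying limits of translates and classifying them goes back to Martel and Merle \cite{MM}. That such limits should be reflectionless is the theme of Remling's theorem \cite{R}, and we identify them by the exponential representation of the Green function, as in \cite{Cr}. The bound in Proposition \ref{prop:small} is a sum rule of the type introduced by Deift and Killip \cite{DK}; see \cite{EK} for the CH spectral problem. Local conservation laws that depend on a spectral parameter were used for estimates by Killip and Vi\c{s}an \cite{KV}. The steps specific to this paper are the analysis along the boundary in Section \ref{sec:4} and the transport estimate in Section \ref{sec:5}.

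The paper has the following structure.

In Section \ref{sec:2}, we construct the global solution and bound its boundary values.

In Section \ref{sec:3}, we estimate the Weyl function at a fixed time, up to the continuous spectrum.

In Section \ref{sec:4}, we follow the Weyl function along the boundary and find the solitons.

In Section \ref{sec:5}, we prove that the radiation travels with the group velocity.

In Section \ref{sec:6}, we solve the inverse problem for the limit profiles.

In Section \ref{sec:7}, we prove the main theorem.

\begin{notations*}
We write $v^\pm=\max(\pm v,0)$ and $\|f\|_{W^{1,\infty}}=\max(\|f\|_\infty,\|f'\|_\infty)$. The spectral parameter is written as
\[
\lambda=k^2+\tfrac14,\qquad k=a+\ii\eps,\qquad \delta=\Im\lambda=2a\eps .
\]
Unless $\lambda$ is said to be real, $a>0$ and $\eps>0$. Constants $C_k$ are locally bounded in this open quadrant. We also set
\[
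\beta=\Im\frac\lambda k=\eps\Big(1-\frac1{4|k|^2}\Big),\qquad
\cg=\frac{\Im(kp)}{\eps}=\frac{\frac14-|k|^2}{2|\lambda|^2}.
\]
At $\eps=0$, $\cg$ is the group velocity of linear waves with wave number $2a$.
\end{notations*}

\section{Global solutions and the boundary flux}\label{sec:2}

We use the linear theory of transport with inflow \cite{Bo}. It is stated there for bounded domains and applies here by finite speed of propagation. Let $u$ and $u_x$ be bounded on $(0,\infty)\times(0,T)$, with $u(0,t)=v(t)$.
\begin{enumerate}[(i)]
\item Every bounded distributional solution $w$ of \eqref{CHw} is continuous in $t$ with values in $L^1_{\rm loc}$. It has a trace $w(0,t)$, defined for a.e.\ $t$ with $v(t)\ne0$, for which Green's formula holds. The chain rule applies to $\Gamma(w)$ for $\Gamma\in C^1$, with trace $\Gamma(w(0,t))$.
\item For bounded $w_0,w_b\ge0$, exactly one such solution takes the data \eqref{data}. It satisfies
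\begin{equation}\label{linf}
0\le w(\cdot,t)\le\max\big(\|w_0\|_\infty,\|w_b\|_{L^\infty(0,t)}\big)\exp\Big(2\int_0^t\|u_x\|_\infty\Big).
\end{equation}
\end{enumerate}
A \emph{solution} of \eqref{CHw}, \eqref{data} is a function $w\ge0$, bounded on bounded time intervals, that solves the problem in this sense with its own velocity $u$. Equation \eqref{rlaw} follows by taking $\Gamma(w)=\sqrt{w+\eta}$ and letting $\eta\to0$. Since $u_xw=\partial_x(u+\frac12u^2-\frac12u_x^2)$, we also have
\begin{gather}
m_t+f_x=0,\qquad f:=um+2u+\tfrac12(u^2-u_x^2),\label{mlaw}\\
\partial_t(r-1)^2+\partial_x\Big(u(r-1)^2+\tfrac12(u^2-u_x^2)\Big)=0.\label{elaw}
\end{gather}

\begin{theorem}\label{thm:global}
Problem \eqref{CHw}, \eqref{data} has a unique global solution. For all $t\ge0$,
\begin{equation}\label{balance}
\int_0^\infty(r-1)^2\dd x+\int_0^t\Big(v^-(r-1)^2+\frac{u_x^2}2\Big)\Big|_{x=0}\dd\tau\le E,
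\end{equation}
where
\[
E:=\int_0^\infty(\sqrt{w_0}-1)^2\dd x+\int_0^\infty\Big(v^+(\sqrt{w_b}-1)^2+\frac{v^2}2\Big)\dd t.
\]
Moreover, $u(\cdot,t)$ is bounded in $H^1\cap W^{1,\infty}$ uniformly in $t$.
\end{theorem}

\begin{proof}
\textbf{Step 1: local existence.} Let $\mathcal G$ be the Dirichlet inverse of $1-\partial_x^2$. For $\tau>0$, solve the linear problem on successive intervals of length $\tau$ with the velocity
\[
u^\tau(\cdot,t)=v(t)\eul^{-x}+\mathcal G\big(w^\tau(\cdot,t-\tau)-1\big),
\]
where $w^\tau=w_0$ for $t\le0$. By \eqref{linf}, $w^\tau$ is uniformly bounded on an interval $[0,T_0]$ that depends only on bounds for the data. The equation makes $w^\tau$ equicontinuous in $t$ in the weak-$*$ topology. Along a sequence $\tau\to0$, the functions $w^\tau$ and their boundary fluxes converge weakly-$*$, while $u^\tau$ and $u^\tau_x$ converge locally uniformly. The limit is a solution.

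\textbf{Step 2: the balance law.} While $w$ is bounded, $|m|\le C|r-1|$. Hence, for $0<\alpha\le1$,
\[
\int\eul^{-\alpha x}(u^2+u_x^2)\dd x\le Cv^2+C\int\eul^{-\alpha x}(r-1)^2\dd x .
\]
Test \eqref{elaw} with $\eul^{-\alpha x}$, apply Gronwall's inequality, and let $\alpha\to0$. This gives \eqref{balance}.

Now $m=2(r-1)+(r-1)^2$ is bounded in $L^2+L^1$ in terms of $E$, which gives the bounds on $u$. By \eqref{linf}, $w$ remains bounded on finite time intervals, so the solution is global.

\textbf{Step 3: uniqueness.} Let $\mathcal Jh=\int_x^\infty\eul^{x-y}h(y)\dd y$ and $A=\mathcal Jm=u+u_x$. Applying $\mathcal J$ to \eqref{mlaw} shows that $A$ is Lipschitz on bounded time intervals and
\[
A_t+uA_x=f_0-\mathcal J(f_0+u_xA),\qquad f_0=2u+\tfrac12(u^2-u_x^2).
\]
The same equation holds on $x=0$, with $v(A-m)$ in place of $uA_x$.

For two solutions, put $B=A_1-A_2$ and $z(t)=\|B(\cdot,t)\|_\infty$. Since $u_1-u_2=\int_0^x\eul^{y-x}B\dd y$, we have
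\[
|B_t+u_1B_x|\le Cz,\qquad \Big|\frac{\mathrm d}{\mathrm dt}B(0,t)\Big|\le Cz+Cv^- .
\]
By Fubini's theorem and continuity, the first bound holds along every characteristic of $u_1$ in $x>0$.

Let $z_\alpha(t)=\max_x\eul^{-\alpha x}|B(x,t)|$, attained at $x_0$. If $x_0>0$ or $v(t)<0$, follow the characteristic through $(x_0,t)$ backward for a short time. Otherwise follow the boundary, and note that $v^-(\tau)\to0$ as $\tau\uparrow t$. In both cases the upper left Dini derivative of $z_\alpha$ at $t$ is at most $Cz(t)$. Thus $z_\alpha(t)\le C\int_0^tz$. Letting $\alpha\to0$ gives $z=0$.
\end{proof}

Set $e(t)=|v|(r(0,t)-1)^2$. Then $e\in L^1(0,\infty)$ by \eqref{balance} and (H3), and $|vm(0,t)|\le2e+|v|$. Consequently,
\begin{equation}\label{bdry}
b(t):=|v(t)|+|u_x(0,t)|+|v(t)m(0,t)|\in L^2(0,\infty)+L^1(0,\infty).
\end{equation}

\section{Eigenfunctions and spectral functions}\label{sec:3}

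In this section time is fixed. Let $\mathcal W$ be the set of bounded $w\ge0$ on $\R$ with $\int(\sqrt w-1)^2\le E$. We always extend $w(\cdot,t)$ by $1$ to $x<0$, so that $w(\cdot,t)\in\mathcal W$. For $w\in\mathcal W$,
\begin{equation}\label{W}
\|m\|_{L^2+L^1}\le C,\qquad \int_x^yw\ge\frac{y-x}2-E\quad(x<y),\qquad |\{w<\tfrac14\}|\le4E.
\end{equation}
Every sequence in $\mathcal W$ has a subsequence converging vaguely to a measure. We denote the set of these limits by $\overline{\mathcal W}$. For $w\in\overline{\mathcal W}$, $w-1$ is the sum of an $L^2$ function and a finite measure.

Give $H^1(\R)$ the scalar product $\langle h_1,h_2\rangle=\int(h_1'\bar h_2'+\frac14h_1\bar h_2)$, and define $K_w$ by $\langle K_wh_1,h_2\rangle=\int h_1\bar h_2\dd w$. We use the following standard facts.
\begin{itemize}
\item The operators $K_w\ge0$ are uniformly bounded on $\overline{\mathcal W}$, and vague convergence of $w$ implies strong convergence of $K_w$.
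\item The difference $K_w-K_1$ is compact, so the essential spectrum of $K_w$ is $[0,4]$. The same holds on $H_0^1(0,\infty)$.
\item For real $\lambda=\frac14-\kappa^2$ with $\kappa>0$, the first equation in \eqref{Lax} has an exponential dichotomy near $\pm\infty$. At each end, a nonzero solution has size $\eul^{\kappa|x|+o(|x|)}$ or $\eul^{-\kappa|x|+o(|x|)}$.
\end{itemize}
We call $\lambda\in(0,\frac14)$ an \emph{eigenvalue} of $w$ if $1/\lambda$ is an eigenvalue of $K_w$, and a \emph{Dirichlet eigenvalue} if this holds on $H^1_0(0,\infty)$. All these eigenvalues are simple.

\subsection{The Weyl function}

Let $w\in\mathcal W$, and let $\psi$ be the solution of the first equation in \eqref{Lax} that decays at $+\infty$. The Weyl function $M=\psi_x/\psi$ is meromorphic in $\lambda\in\mathbb C\setminus[\frac14,\infty)$. Put
\[
Y=\Im M,\qquad \mu=M-\ii k,\qquad \varrho=\frac{\delta w}{Y}.
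\]
Then
\begin{equation}\label{ricc}
\mu_x+2\ii k\mu+\mu^2=-\lambda m,\qquad
Y|\psi|^2=\delta\int_x^\infty w|\psi|^2,\qquad \partial_x\ln(Y|\psi|^2)=-\varrho .
\end{equation}

\begin{lemma}\label{lem:lower}
Let $L=4E+3$, and let $\lambda$ range over a bounded subset of $\mathbb C$. There is $c>0$ such that, for all $w\in\mathcal W$, every solution of the first equation in \eqref{Lax} satisfies
\[
\int_x^{x+L}w|\psi|^2\ge c\big(|\psi(x)|^2+|\psi_x(x)|^2\big).
\]
\end{lemma}

\begin{proof}
Otherwise there are $w_n,\lambda_n,\psi_n$ with Cauchy data of norm one at $0$ and $\int_0^Lw_n|\psi_n|^2\to0$. Then $w_n\psi_n\to0$ in $L^1(0,L)$. A subsequence of $\psi_n$ therefore converges in $C^1[0,L]$ to a nonzero solution of $\psi''=\psi/4$. This limit has at most one zero, so it has none on one of the intervals $[0,2E+1]$ and $[2E+2,L]$. On that interval $\int w_n\ge\frac12$ by \eqref{W}, a contradiction.
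\end{proof}

For bounded $k$, the lemma and \eqref{ricc} give
\begin{equation}\label{apriori}
\delta\,\frac{1+|M|^2}{Y}\le C .
\end{equation}
Thus $|M|+1/Y\le C_k$. By \eqref{W} and \eqref{ricc}, $|\psi(y)/\psi(x)|\le C_k\eul^{-(y-x)/C_k}$ for $y\ge x$. The Riccati equation integrates to
\begin{equation}\label{muint}
\mu(x)=\lambda\int_x^\infty m(y)\frac{\psi(y)}{\psi(x)}\eul^{\ii k(y-x)}\dd y.
\end{equation}
Hence $\mu(x)\to0$ as $x\to\pm\infty$, and
\begin{equation}\label{muL2}
\|\mu\|_{L^2(\R)}+\|\mu\|_\infty\le C_k .
\end{equation}

\subsection{Estimates near the continuous spectrum}

Fix a compact interval $I\subset(0,\infty)$, and let $a\in I$ and $0<\eps\le1$. Constants in this subsection depend only on $E$ and $I$. Introduce
\[
s=\frac{\mu}{\mu+2\ii a},\qquad \sigma=\frac{|s|^2}{1-|s|^2},\qquad
g=\eps\sigma(1-\Re s),\qquad \gamma=\sqrt{\eps(1+\sigma)g}.
\]
Here $|s|<1$, and
\begin{equation}\label{sforms}
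M=\frac{\ii k+\ii\bar ks}{1-s},\qquad 1+\sigma=\frac{|\mu+2\ii a|^2}{4aY},\qquad
\frac aY=|1-s|^2(1+\sigma)=1+2\sigma(1-\Re s)-2\Re s .
\end{equation}
The function $g\ge0$ measures the radiation with spectral parameter near $a$, and $\gamma$ will control all errors.

By \eqref{apriori}, $\eps(1+\sigma)\le C$. Since $(1+\sigma)(1-\Re s)\ge\frac12$ and $|1-s|^2\le2(1-\Re s)$, we have
\begin{equation}\label{elem}
\eps|s|^2\le2g,\qquad \eps^2\sigma\le2\gamma^2,\qquad
g+\eps|s|+\eps(1+\sigma)|s||1-s|\le C\gamma\le C\eps(1+\sigma).
\end{equation}

\begin{lemma}\label{lem:ident}
With $\mathcal R$ denoting any term of size $O(\gamma^2+|m|\gamma)$,
\begin{gather}
\eps s=\frac{\eps\lambda m}{4ak}-\partial_x\frac{\eps s}{2\ii k}+\mathcal R,\qquad
\eps\sigma s=-\partial_x\frac{\eps\sigma s}{2\ii a}+\mathcal R,\qquad
\eps\sigma_x=4\gamma^2+O(|m|\gamma),\label{id1}\\
P:=\varrho-2\eps-\beta m=4g+\partial_x\Big(2\eps\Im\frac sk\Big)+\mathcal R.\label{id2}
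\end{gather}
\end{lemma}

\begin{proof}
The Riccati equation becomes
\begin{equation}\label{seq}
s_x=-2\ii as+2\eps s(1-s)-\frac{\lambda m}{2\ii a}(1-s)^2,
\end{equation}
or equivalently
\begin{equation}\label{seq2}
s=-\frac{s_x}{2\ii k}-\frac{\eps s^2}{\ii k}+\frac{\lambda m(1-s)^2}{4ak}.
\end{equation}
With \eqref{elem}, this gives the first identity in \eqref{id1}.

Next, $\sigma_x=2(1+\sigma)^2\Re(\bar ss_x)$ and $\Im(\bar s(1-s)^2)=-(1-|s|^2)\Im s$. Hence
\[
\eps\sigma_x=4\gamma^2+\frac{\eps m}a(1+\sigma)\Big[\Re\lambda\,\Im s-\delta(1+\sigma)\Re\big(\bar s(1-s)^2\big)\Big].
\]
The bracket is $O(|s||1-s|)$, because $|\Im s|\le2|s||1-s|$ and $\delta(1+\sigma)\le C$. This proves the third identity. The second follows from the third, \eqref{seq} and the product rule.

Finally, $\varrho=2\eps w+4wg-4\eps w\Re s$ by \eqref{sforms}, and $2\eps-\beta=\frac\eps a\Re\frac\lambda k$. Inserting \eqref{seq2} in the term $-4\eps\Re s$, we obtain
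\begin{equation}\label{id3}
P=4wg+\partial_x\Big(2\eps\Im\frac sk\Big)+R_0,\qquad |R_0|\le C\big(\eps^2|s|^2+\eps|m||s|\big).
\end{equation}
By \eqref{elem}, this implies \eqref{id2}.
\end{proof}

\begin{proposition}\label{prop:small}
There is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, $w\in\mathcal W$ and $V\in L^2(\R)+L^1(\R)$,
\[
\int_I\int_\R\big(\gamma^2+|V|\gamma\big)\dd x\dd a\le C\big(1+\|V\|_{L^2+L^1}\big)|\ln\eps|^{-1/2}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a sum rule.} By \eqref{ricc},
\begin{equation}\label{h0}
\Im\frac{\mu^2}k=P-\partial_xh_0,\qquad h_0:=\Im\frac\mu k-\ln\frac Ya .
\end{equation}
Fix $x$ and consider the harmonic function of $k$
\[
H(k)=\Im\frac{\int_x^\infty\mu^2\dd y-\mu(x)}{k}+2\ln|M(x)+\ii| .
\]
Integrating \eqref{h0} and using \eqref{id3}, we find
\[
H=\int_x^\infty(4wg+R_0)\dd y-2\eps\Im\frac{s(x)}k+\ln\frac{a|M(x)+\ii|^2}{Y(x)} .
\]
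We work on a compact interval $I'\subset(0,\infty)$ that contains $I$ in its interior. We have $|R_0|\le C\eps g+C(r-1)^2$. Also $4wg\ge g$ outside a set of measure at most $4E$, and $g\le C$ everywhere. Therefore, for $a\in I'$ and $\eps\le\eps_1$ with $\eps_1$ small,
\[
H\ge\frac12\int_x^\infty g\dd y+\ln(1+\sigma(x))-C .
\]
So $H+C$ is nonnegative and harmonic for $(a,\eps)\in I'\times(0,\eps_1]$. By \eqref{muL2}, its value at the center of this rectangle is bounded independently of $x$ and $w$. Seen from that point, the harmonic measure of $I'\times[\eps,\eps_1]$ has density bounded below on $I\times\{\eps\}$, uniformly for $\eps\le\eps_1/4$. It follows that
\begin{equation}\label{sumrule}
\int_I\int_\R g\dd x\dd a+\sup_x\int_I\ln(1+\sigma)\dd a\le C .
\end{equation}

\textbf{Step 2: smallness.} Since $1+\sigma\le C/\eps$, convexity of the exponential gives
\[
1+\sigma\le1+\frac{C}{\eps}\,\frac{\ln(1+\sigma)}{\ln(C/\eps)} .
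\]
Thus $\sup_x\int_I\eps(1+\sigma)\dd a\le C|\ln\eps|^{-1}$. By \eqref{elem}, the function $x\mapsto\int_I\gamma\dd a$ is $O(|\ln\eps|^{-1})$ in $L^\infty$. By the Cauchy--Schwarz inequality and \eqref{sumrule}, it is $O(|\ln\eps|^{-1/2})$ in $L^2$. This bounds the term with $V$. Integrating the last identity in \eqref{id1} gives $\int\gamma^2\dd x\le C\int|m|\gamma\dd x$, which is the case $V=m$.
\end{proof}

\section{Compatibility of initial and boundary values}\label{sec:4}

We now return to the solution given by Theorem \ref{thm:global}.

\subsection{The Weyl function along the boundary}

\begin{lemma}\label{lem:time}
The Weyl function is Lipschitz in $(x,t)$ on bounded time intervals, and
\begin{equation}\label{Mt}
M_t=\partial_x\Big(\frac{u_x}2-(u+p)M\Big)=(u+p)(M^2+k^2)+\lambda um+\frac u2-u_xM .
\end{equation}
The last expression also gives $M_t$ on $x=0$. Moreover, for each real $\lambda\in(0,\frac14)$ there is a real solution $\psi\not\equiv0$ of \eqref{Lax} that decays as $x\to\infty$ for every $t$. It satisfies
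\begin{equation}\label{psixt}
\psi_{xt}=\Big((u+p)k^2+\lambda um+\frac u2\Big)\psi-\frac{u_x}2\psi_x ,
\end{equation}
and both $t$-equations also hold on $x=0$.
\end{lemma}

\begin{proof}
By the Riccati equation,
\[
M(x,t')-M(x,t)=\lambda\int_x^\infty\big(w(y,t')-w(y,t)\big)\frac{\psi(y,t)\psi(y,t')}{\psi(x,t)\psi(x,t')}\dd y .
\]
The kernel is bounded in $W^{1,1}(x,\infty)$, and $w(\cdot,t')-w(\cdot,t)=-\partial_y\int_t^{t'}f$. Integration by parts gives the Lipschitz bound in $t$.

The function $Z=M_t+\partial_x((u+p)M-u_x/2)$ is bounded on bounded time intervals. Using $M_x=\frac14-\lambda w-M^2$, one finds in the sense of distributions
\[
Z_x+2MZ=-\lambda\big(w_t+(uw)_x+u_xw\big)=0 .
\]
Hence $Z\exp(2\int_0^xM)$ does not depend on $x$. It tends to zero as $x\to\infty$, so $Z=0$. The second form of \eqref{Mt} follows from the Riccati equation. It passes to $x=0$ because $(uw)(x,\cdot)$ tends weakly-$*$ to $vw(0,\cdot)$.

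For nonreal $\lambda$, the first form of \eqref{Mt} shows that $\psi$ can be normalized so as to solve both equations in \eqref{Lax}. Then \eqref{psixt} follows by differentiation. Near a real $\lambda\in(0,\frac14)$, choose a nonvanishing holomorphic vector $(\psi,\psi_x)(0,0)$ with ratio $M(0,0,\lambda)$. Solve first along $x=0$ and then in $x$. The result is holomorphic in $\lambda$, and all the assertions extend by analytic continuation.
\end{proof}

\begin{proposition}\label{prop:boundary}
If $|k|\ne\frac12$, then $\mu(0,\cdot)\in L^2(0,\infty)$ and $\mu(0,t)\to0$ as $t\to\infty$. The $L^2$ norm is locally bounded in $k$.
\end{proposition}

\begin{proof}
We have $a\le|M+\ii k|\le C_k$. So $z=\mu/(M+\ii k)$ is bounded and comparable to $\mu$ in modulus. On $x=0$, \eqref{Mt} gives
\[
z_t=2\ii kp\,z+O(b(t)),\qquad \Re(2\ii kp)=-2\eps\cg\ne0 .
\]
If $\cg>0$, apply Duhamel's formula forward from $t=0$. If $\cg<0$, apply it backward from $t=\infty$, which is possible because $z$ is bounded. In both cases the claim follows from \eqref{bdry} and Young's inequality.
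\end{proof}

\begin{remark}
For $|k|>\frac12$, the backward formula expresses $M(0,0,\lambda)$ through the future boundary values. It plays the role of the global relation of \cite{F02,BS08}. For $|k|<\frac12$, boundedness imposes no restriction on the data.
\end{remark}

\subsection{The discrete spectrum}

In this subsection $\lambda=\frac14-\kappa^2\in(0,\frac14)$ with $\kappa>0$, and $\psi$ is the real solution of Lemma \ref{lem:time}. Write
\[
(\kappa\psi-\psi_x)+\ii(\kappa\psi+\psi_x)=R\eul^{\ii\theta},\qquad R>0,
\]
so that $M=\kappa\tan(\theta-\frac\pi4)$. With $q=|u|+|u_x|+|um|$, equations \eqref{Lax} and \eqref{psixt} give
\begin{equation}\label{pruefer}
\begin{gathered}
(\ln R)_x=-\kappa\cos2\theta+O(|m|),\\
\theta_t=-p\kappa\sin2\theta+O(q),\qquad (\ln R)_t=p\kappa\cos2\theta+O(q),
\end{gathered}
\end{equation}
locally uniformly in $\lambda$. On $x=0$ we have $q=b$.

\begin{proposition}\label{prop:Lambda}
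There is an empty, finite or infinite set $\Lambda=\{\lambda_1<\lambda_2<\dots\}\subset(0,\frac14)$, which can accumulate only at $\frac14$, with the following properties.
\begin{enumerate}[(i)]
\item As $t\to\infty$, $M(0,t,\lambda)\to\kappa$ if $\lambda\in\Lambda$, and $M(0,t,\lambda)\to-\kappa$ otherwise.
\item If $\lambda\notin\Lambda$ and $t$ is large, then $w(\cdot,t)$ has exactly $\#(\Lambda\cap(0,\lambda))$ Dirichlet eigenvalues in $(0,\lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $x=0$, the function $M$ increases with $\lambda$, and its poles are the Dirichlet eigenvalues. Since $K_w$ is uniformly bounded, $M=-\frac12+O(\lambda)$ as $\lambda\to0$, uniformly in $t$. We can therefore choose a jointly continuous branch $\theta(t,\lambda)$ on $x=0$ that tends to $0$ as $\lambda\to0$, uniformly in $t$.

By \eqref{bdry}, $\int_t^{t+1}b\to0$. Comparing \eqref{pruefer} with the unperturbed equation on unit time intervals gives the following trapping property. For each $\eta>0$ and each compact set of $\lambda$, there is $t_0$ such that, if $|\theta(t_1,\lambda)-\ell\pi|\le\frac\pi2-\eta$ for some $t_1\ge t_0$ and $\ell\in\mathbb Z$, then $\theta(t,\lambda)\to\ell\pi$.

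It follows that $\theta(t,\lambda)\to\frac\pi2\iota(\lambda)$ for an integer $\iota(\lambda)$, which is $0$ for small $\lambda$. By trapping and continuity at a fixed large time, $\iota$ is constant near any point where it is even. Near a point where it is odd, it differs from its value there by at most $1$.

The continuous branch of $\arctan M$ increases with $\lambda$. Its limit as $t\to\infty$ equals
\[
\tfrac\pi2\iota-\arctan\kappa\quad\text{for even }\iota,\qquad
\tfrac\pi2(\iota-1)+\arctan\kappa\quad\text{for odd }\iota .
\]
Since $\kappa$ is strictly decreasing in $\lambda$, the function $\iota$ is nondecreasing and takes each odd value at most once.

Let $\Lambda$ be the set where $\iota$ is odd. Then $\Lambda$ is discrete, $\iota(\lambda_j)=2j-1$, and $\iota(\lambda)=2\#(\Lambda\cap(0,\lambda))$ for $\lambda\notin\Lambda$. This proves (i). The number of poles of $M$ below $\lambda$ is the number of integers $\ell\ge0$ with $\frac{3\pi}4+\ell\pi<\theta(t,\lambda)$, which proves (ii).
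\end{proof}

For $\lambda_j\in\Lambda$, put $c_j=1/(2\lambda_j)>2$. Let $\psi_j$ be the corresponding solution, and let $x_j(t)\ge0$ be a point where $|\psi_j(\cdot,t)|$ is maximal.

\begin{proposition}\label{prop:location}
As $t\to\infty$, $x_j(t)=c_jt+o(t)$.
\end{proposition}

\begin{proof}
Let $\lambda=\lambda_j$, so that $p=c_j$. We first show that
\begin{equation}\label{cone}
\ln R(x,t)\le-\kappa|x-pt|+o(x+t)\qquad(t\to\infty),
\end{equation}
uniformly in $x\ge0$. On $x=0$ we have $\cos2\theta\to-1$, so $\ln R(0,t)=-p\kappa t+o(t)$. Since $\int_0^x|m|\le C(\sqrt x+1)$, \eqref{pruefer} gives $\ln R(x,t)\le\kappa(x-pt)+o(x+t)$.

For the other bound, note that $\ln R(x,0)=-\kappa x+o(x)$, and that $q(\cdot,t)$ is uniformly bounded in $L^2+L^1$. By Fubini's theorem, for $t\ge1$ there is $x'\in[x,x+t^{2/3}]$ with $\int_0^tq(x',\tau)\dd\tau\le Ct^{2/3}$. Integrate \eqref{pruefer} from $(x',0)$ to $(x',t)$, and then to $(x,t)$. This gives $\ln R(x,t)\le-\kappa(x-pt)+o(x+t)$ and completes the proof of \eqref{cone}.

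The Lax pair implies
\[
(w\psi^2)_t+\partial_x\Big(uw\psi^2+\frac{\frac14\psi^2-\psi_x^2}{2\lambda^2}\Big)=0 .
\]
Put $\mathcal N(t)=\int_0^\infty w\psi^2\dd x$. On $x=0$ we have $\frac14\psi^2-\psi_x^2=(\lambda+o(1))\psi^2$ and $vw\ge-2e-2|v|$, where $v\to0$. Hence, for large $t$,
\[
\mathcal N'\ge-2e\,\psi(0,t)^2\ge-Ce\,\mathcal N
\]
by Lemma \ref{lem:lower}. Since $e\in L^1$, $\mathcal N$ is bounded below by a positive constant.

For each $\eta>0$, \eqref{cone} shows that $\psi^2$ is exponentially small in $t$ on the set $|x-pt|\ge\eta t$, and that this set contributes $o(1)$ to $\mathcal N$. So $\max\psi^2\ge c/t$, and the maximum is attained where $|x-pt|<\eta t$.
\end{proof}

\section{Transport of the radiation}\label{sec:5}

In this section, $I\subset(0,\infty)\setminus\{\frac12\}$ is a compact interval, $a\in I$, and $\eps$ is so small that $|k|\ne\frac12$ and $\eps\le\eps_0$. Put
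\[
\mathcal E=\gamma^2+(|m|+|u|)\gamma+\eps\big(|um|+u^2+u_x^2\big).
\]
By Theorem \ref{thm:global} and Proposition \ref{prop:small},
\begin{equation}\label{Esmall}
\sup_{t\ge0}\int_I\int_0^\infty\mathcal E\dd x\dd a\le C|\ln\eps|^{-1/2}.
\end{equation}
Constants $C$, including those implied by $O(\mathcal E)$, do not depend on $\eps$.

\begin{lemma}\label{lem:law}
Let $F=(u+p)\mu^2-u_x\mu+\frac\lambda2(u_x^2-u^2)$. Then
\begin{equation}\label{law}
(\mu^2)_t+F_x=0 .
\end{equation}
Moreover, there are functions $h_1,h_2$ with $|h_0|+|h_1|\le C_k|\mu|$ and $|h_2|\le C_k(|\mu|+|u_x|)$ such that
\begin{equation}\label{closure}
\Im\frac{\mu^2}k=4g+\partial_x(h_1-h_0)+O(\mathcal E),\qquad
\Im\frac Fk=4\cg g+\partial_th_0+\partial_xh_2+O(\mathcal E).
\end{equation}
\end{lemma}

\begin{proof}
The first form of \eqref{Mt} gives
\[
(\mu^2)_t+F_x=-u_x\big(\mu_x+2\ii k\mu+\mu^2+\lambda m\big)=0 .
\]
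The first formula in \eqref{closure} follows from \eqref{h0} and \eqref{id2}, with $h_1=2\eps\Im(s/k)$.

For the second, let $S=\frac12u_x-(u+p)M$. The second form of \eqref{Mt} yields the identities
\begin{gather*}
F=\mu_t-\lambda f+2\ii k(S+\ii kp),\\
\partial_t\ln Y+2\Re S=u\varrho+\frac{\delta(\frac14-|M|^2)}{2|\lambda|^2Y}.
\end{gather*}
By \eqref{sforms},
\[
\frac{a(\frac14-|M|^2)}{Y}=\Big(\frac14-|k|^2\Big)(1+2\sigma)-2(1+\sigma)\Re(\bar\lambda s).
\]
Combining these three formulas with $\Re(\ii kp)=-\eps\cg$, we obtain the exact identity
\begin{equation}\label{flux}
\Im\frac Fk-\partial_th_0=u\varrho+4\cg\eps\sigma-2\eps(1+\sigma)\Re\frac s\lambda-\beta f .
\end{equation}

Write $\simeq$ for equality up to $O(\mathcal E)$ and the $x$-derivative of a function bounded by $C_k(|\mu|+|u_x|)$. Since $\varrho=2\eps w+4wg-4\eps w\Re s$ and $\beta=O(\eps)$, we have
\[
u\varrho\simeq2\eps u,\qquad \beta f\simeq2\beta u .
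\]
By \eqref{id1}, $\eps\sigma s\simeq0$, so $\eps\sigma\simeq g$. By \eqref{id1} and $m=u-\partial_xu_x$,
\[
2\eps(1+\sigma)\Re\frac s\lambda\simeq\frac{\eps m}{2|k|^2}\simeq\frac{\eps u}{2|k|^2}.
\]
The terms linear in $u$ cancel, because $2\eps-\eps/(2|k|^2)=2\beta$. Thus the right side of \eqref{flux} is $\simeq4\cg g$.
\end{proof}

\begin{proposition}\label{prop:transport}
For every $d>0$ there is $C$, independent of $\eps$, such that
\[
\limsup_{T\to\infty}\int_I\int_{x>0,\ |x-\cg T|\ge dT}g(x,T,k)\dd x\dd a\le C|\ln\eps|^{-1/2}.
\]
\end{proposition}

\begin{proof}
Choose a smooth function $0\le\chi\le1$ with $\chi(z)=0$ for $|z|\le d/2$ and $\chi(z)=1$ for $|z|\ge d$. Put $\phi(x,t)=\chi((x-\cg t)/T)$. Both $\mu^2$ and $F$ are uniformly bounded in $L^1_x$. Testing \eqref{law} with $\phi$ gives
\begin{multline}\label{tested}
\int_0^\infty\phi\Im\frac{\mu^2}k\Big|_{t=T}\dd x=\int_0^\infty\phi\Im\frac{\mu^2}k\Big|_{t=0}\dd x+\int_0^T\phi\Im\frac Fk\Big|_{x=0}\dd t\\
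+\int_0^T\!\!\int_0^\infty\phi_x\Im\frac{F-\cg\mu^2}k\dd x\dd t .
\end{multline}
Fix $k$ and let $T\to\infty$. The first term on the right tends to zero, since it involves only $x\ge dT/2$. The second involves only $t\ge dT/(2|\cg|)$. It also tends to zero, because $F(0,\cdot)\in L^1(0,\infty)$ by \eqref{balance} and Proposition \ref{prop:boundary}.

In the third term, \eqref{closure} gives
\[
\Im\frac{F-\cg\mu^2}k=(\partial_t+\cg\partial_x)h_0+\partial_x(h_2-\cg h_1)+O(\mathcal E).
\]
The functions $h_i$ are bounded in $L^\infty_tL^2_x$, and their traces on $x=0$ belong to $L^2_t$. We have $(\partial_t+\cg\partial_x)\phi_x=0$, $\phi_x=O(T^{-1})$ and $\phi_{xx}=O(T^{-2})$. At each time, $\phi_x$ is supported in a set of length $O(T)$. After integration by parts, the terms containing the $h_i$ therefore contribute $O(T^{-1/2})$.

In the same way, and because $\mu(0,T)\to0$, the left side of \eqref{tested} equals $4\int\phi g+O(\int\mathcal E)+o(1)$. Altogether,
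\[
4\int_0^\infty\phi g\big|_{t=T}\dd x\le C\int_0^\infty\mathcal E\big|_{t=T}\dd x+\frac CT\int_0^T\!\!\int_0^\infty\mathcal E\dd x\dd t+o(1).
\]
For fixed $\eps$, the terms $o(1)$ are bounded uniformly in $a\in I$. Integrate over $I$, and apply dominated convergence and \eqref{Esmall}.
\end{proof}

\section{Limit profiles: the inverse problem}\label{sec:6}

Let $t_n\to\infty$ and $x_n\ge0$. If $w(x_n+\cdot,t_n)$ converges vaguely, we call its limit $w_\infty\in\overline{\mathcal W}$ a \emph{profile} along $(x_n,t_n)$. Every such sequence has a subsequence with a profile.

For $w\in\overline{\mathcal W}$, put $e_x=\eul^{-|\cdot-x|/2}$ and define
\[
G(x,\lambda)=\langle(1-\lambda K_w)^{-1}e_x,e_x\rangle,\qquad U=\tfrac12\eul^{-|\cdot|}*(w-1).
\]
Then $G$ is the diagonal Green function of the first equation in \eqref{Lax}. It is a Herglotz function of $\lambda$, and for nonreal $\lambda$ it is continuous under vague convergence of $w$. Moreover,
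\begin{equation}\label{G0}
G(x,\lambda)=1+2\lambda\big(1+U(x)\big)+O(\lambda^2),\qquad \lambda\to0.
\end{equation}
Writing $G$ as the product of the solutions decaying at $\pm\infty$, with Wronskian one, gives the identity of measures
\begin{equation}\label{Geq}
2GG_{xx}=G_x^2-1+(1-4\lambda w)G^2 .
\end{equation}
We call $w$ \emph{reflectionless} if, for every $x$, $\arg G(x,\lambda+\ii0)=\pi/2$ for a.e.\ $\lambda>\frac14$.

\begin{proposition}\label{prop:refl}
Every profile is reflectionless.
\end{proposition}

\begin{proof}
For $w\in\mathcal W$, let $M^-$ be the logarithmic derivative of the solution decaying at $-\infty$. Put $Y^-=-\Im M^->0$ and $\mu^-=M^-+\ii k$. The results of Section \ref{sec:3} apply to $M^-$ after the reflection $x\mapsto-x$, and we mark the corresponding quantities with a minus sign. We have $G=1/(M^--M)$. Set
\[
D=\frac{|M-M^-|^2}{4YY^-}\ge1 .
\]
Then
\begin{equation}\label{Dbounds}
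\cos^2\arg G\le1-\frac1D\le\ln D\le\frac{\eps^2}{a^2}+C_k\big(|\mu|+|\mu^-|\big).
\end{equation}
Since the Wronskian is constant, \eqref{ricc} gives $(\ln D)_x=\varrho-\varrho^-=P-P^-$. We apply \eqref{id2} to both terms and use $g^-\ge0$ and Proposition \ref{prop:small}. For $x'\le x$ this yields
\begin{equation}\label{Dineq}
\int_I\ln D(x)\dd a\le\int_I\ln D(x')\dd a+4\int_I\int_{x'}^xg\dd y\dd a+C|\ln\eps|^{-1/2}.
\end{equation}

Let $w_\infty$ be a profile along $(x_n,t_n)$. Passing to a subsequence, we may assume that $x_n/t_n\to\xi\in[0,\infty]$. Let $I\subset(0,\infty)\setminus\{\frac12\}$ be a compact interval on which $\cg|_{\eps=0}\ne\xi$. Choose $d>0$ so that $|\cg-\xi|\ge3d$ for $a\in I$ and all small $\eps$. Fix such an $\eps$, fix $x\in\R$, and put $y_n=x_n+x$. We choose $x'_n\le y_n$ as follows.
\begin{itemize}
\item If $y_n\ge dt_n$, use \eqref{muL2} to find $x_n'\in[y_n-dt_n,y_n]$ at which $\int_I(|\mu|^2+|\mu^-|^2)\dd a=O(1/t_n)$.
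\item If $y_n<dt_n$, take $x_n'=\min(y_n,0)$. There $\mu^-=0$ and, by \eqref{muint}, $|\mu|\le C_k|\mu(0,t_n)|$. The latter tends to zero by Proposition \ref{prop:boundary}.
\end{itemize}
In both cases, \eqref{Dbounds} gives $\limsup\int_I\ln D(x_n',t_n)\dd a\le C\eps^2$. For large $n$, the interval $(x_n',y_n)$ lies in the set $\{y>0:|y-\cg t_n|\ge dt_n\}$.

Now \eqref{Dineq} and Proposition \ref{prop:transport} show that the Green function of $w_\infty$ satisfies
\[
\int_I\cos^2\arg G\big(x,(a+\ii\eps)^2+\tfrac14\big)\dd a\le C|\ln\eps|^{-1/2}.
\]
Let $\eps\to0$. The bounded harmonic function $\arg G$ has nontangential limits almost everywhere, and these equal $\pi/2$ for a.e.\ $a\in I$. The admissible intervals $I$ cover all but finitely many $a>0$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $w\in\overline{\mathcal W}$ be reflectionless.
\begin{enumerate}[(i)]
\item If $w$ has no eigenvalue, then $U=0$.
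\item If $w$ has exactly one eigenvalue $\lambda_0=1/(2c)$, then $U$ is a translate of $\varphi_c$, and $U$ is proportional to the square of the eigenfunction.
\end{enumerate}
\end{proposition}

\begin{proof}
A Herglotz function is determined, up to a positive factor, by the boundary values of its argument. In case (i), $G>0$ on $(-\infty,\frac14)$. Hence $G=(1-4\lambda)^{-1/2}$, and $U=0$ by \eqref{G0}.

In case (ii), $G$ is positive on $(-\infty,\lambda_0)$ and increasing on $(\lambda_0,\frac14)$. So there is $\lambda_*(x)\in[\lambda_0,\frac14]$ with
\[
G=(1-4\lambda)^{-1/2}\,\frac{1-\lambda/\lambda_*}{1-\lambda/\lambda_0}.
\]
Comparison with \eqref{G0} gives $2U=1/\lambda_0-1/\lambda_*$. Therefore $0\le U\le c-2$ and
\[
G=(1-4\lambda)^{-1/2}(1+zU),\qquad z=\frac{2\lambda}{1-2c\lambda}.
\]
The residue at $\lambda_0$ shows that $U$ is a positive multiple of the square of the eigenfunction. Since $w=1+U-U_{xx}$, equation \eqref{Geq} becomes
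\[
4\lambda z(1+zU)(c-U)U_{xx}=z^2U_x^2+\big(1-4\lambda(1+U)\big)(1+zU)^2-(1-4\lambda).
\]
For small negative $\lambda$, the coefficient of $U_{xx}$ does not vanish. Since $U_x$ is bounded, it follows that $U\in C^2$. The identity thus holds at every $x$ and, being rational in $\lambda$, for all $\lambda\ne\lambda_0$.

At a point where $U>0$, take $\lambda=1/(2(c-U))$. Then $z=-1/U$, and the identity reduces to \eqref{soliton}. In particular $|U_x|\le U$, so $U$ never vanishes. Since $U$ tends to zero at $\pm\infty$, it attains a maximum, which equals $c-2$. This is a simple zero of the right side of \eqref{soliton}, so a nonconstant $C^2$ solution cannot stay at that value. Hence $U$ is a translate of $\varphi_c$.
\end{proof}

\section{The main theorem}\label{sec:7}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}, and let $u$ be the global solution of \eqref{CHw}, \eqref{data}. Let $\Lambda=\{\lambda_j\}$ be the set of Proposition \ref{prop:Lambda}, and put $c_j=1/(2\lambda_j)$. There are functions $x_j(t)=c_jt+o(t)$ such that, for every integer $0\le N\le\#\Lambda$,
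\begin{equation}\label{resolution}
\limsup_{t\to\infty}\Big\|u(\cdot,t)-\sum_{j=1}^N\varphi_{c_j}\big(\cdot-x_j(t)\big)\Big\|_{W^{1,\infty}(0,\infty)}\le c_{N+1}-2 .
\end{equation}
If $\Lambda$ is finite and $N=\#\Lambda$, the right side is understood as $0$. If $\Lambda$ is infinite, it tends to $0$ as $N\to\infty$.
\end{theorem}

\begin{proof}
We take the functions $x_j(t)$ of Proposition \ref{prop:location}. Let $w_\infty$ be a profile along $(x_n,t_n)$, with Green function $G_\infty$ and velocity $U_\infty$.

\textbf{Step 1: profiles near the boundary.} Suppose that $x_n\to x_*<\infty$. By Proposition \ref{prop:boundary},
\[
G(0,t_n,\lambda)=\frac{-1}{\ii k+M(0,t_n,\lambda)}\to\frac{\ii}{2k}\qquad(|k|\ne\tfrac12).
\]
Hence $G_\infty(-x_*,\lambda)=(1-4\lambda)^{-1/2}$, which has no pole. An eigenfunction of $w_\infty$ would be a nonzero multiple of $\eul^{\kappa x}$ for $x\le-x_*$, and would produce a pole. So $w_\infty$ has no eigenvalue, and $U_\infty=0$ by Propositions \ref{prop:refl} and \ref{prop:rigid}.

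In particular, the function $U(\cdot,t)$ associated with $w(\cdot,t)$ satisfies $U(0,t)\to0$. Since $u-U=(v-U(0,t))\eul^{-x}$ for $x\ge0$, it suffices to prove \eqref{resolution} with $U$ in place of $u$.

\textbf{Step 2: profiles along $x_j(t)$.} Suppose that $x_n=x_j(t_n)$. The functions
\[
\psi_j(x_n+\cdot,t_n)/\psi_j(x_n,t_n)
\]
are bounded by $1$ on $[-x_n,\infty)$. By the differential equation, they are uniformly Lipschitz on compact sets. A subsequence converges to a bounded solution for $w_\infty$, whose modulus is maximal at $0$ and equals $1$ there. By the exponential dichotomy, it is an eigenfunction with eigenvalue $\lambda_j$.

\textbf{Step 3: there are no other eigenvalues.} Suppose that $x_n\to\infty$ and that $w_\infty$ has an eigenvalue $\lambda$. Translate its eigenfunction by $x_n$ and cut it off near $x=0$. By the strong convergence of $K_w$, this gives approximate eigenvectors of the Dirichlet operator at time $t_n$. So there are Dirichlet eigenvalues tending to $\lambda$, and $\lambda=\lambda_j$ for some $j$ by Proposition \ref{prop:Lambda}(ii).

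We claim that $x_n-x_j(t_n)$ is bounded. Otherwise, along a subsequence, Step 2 provides a second sequence of approximate eigenvectors, asymptotically orthogonal to the first. Then every neighborhood of $\lambda_j$ contains two Dirichlet eigenvalues at time $t_n$ for large $n$. This contradicts Proposition \ref{prop:Lambda}(ii).

Consequently, $x_n/t_n\to c_j$. Since the speeds $c_j$ are distinct, a profile has at most one eigenvalue. Propositions \ref{prop:refl} and \ref{prop:rigid} now leave two possibilities:
\begin{enumerate}[(a)]
\item $U_\infty=0$;
\item $U_\infty$ is a translate of some $\varphi_{c_j}$, and $x_n-x_j(t_n)$ is bounded.
\end{enumerate}
If $x_n=x_j(t_n)$, then $U_\infty=\varphi_{c_j}$ exactly. Indeed, $U_\infty$ is proportional to the square of the eigenfunction of Step 2, which is maximal at $0$.

\textbf{Step 4: uniform convergence.} In both cases $w_\infty$ has no atoms. Hence $U(x_n,t_n)\to U_\infty(0)$ and $U_x(x_n,t_n)\to U_\infty'(0)$.

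Choose $(x_n,t_n)$ along which the upper limit in \eqref{resolution} is attained, and pass to a subsequence with a profile. We may assume that each difference $x_n-x_j(t_n)$, $j\le N$, has a finite or infinite limit. At most one of these limits is finite.

If the limit is $y\in\R$ for some $j\le N$, then $U_\infty=\varphi_{c_j}(\cdot+y)$. The remainder in \eqref{resolution} and its derivative then tend to zero at $x_n$.

If all the limits are infinite, the sum in \eqref{resolution} and its derivative tend to zero at $x_n$. In this case $U_\infty$ is either zero or a translate of $\varphi_{c_j}$ with $j>N$. Thus $|U_\infty(0)|$ and $|U_\infty'(0)|$ are at most $c_{N+1}-2$.

Finally, if $\Lambda$ is infinite, then $\lambda_j\to\frac14$ and $c_j\to2$.
\end{proof}

\begin{corollary}\label{cor:neumann}
Under {\rm(H1)--(H3)}, the Neumann value $u_x(0,\cdot)$ belongs to $L^2(0,\infty)$, and
\[
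\sup_{0\le x\le2t}\big(|u(x,t)|+|u_x(x,t)|\big)\to0\qquad\text{as }t\to\infty .
\]
The solution tends to zero uniformly on the half-line if and only if $\Lambda$ is empty.
\end{corollary}

\begin{proof}
The first statement is contained in \eqref{balance}. For fixed $N$, the first $N$ solitons tend to zero uniformly in the sector $0\le x\le2t$, so the second follows from \eqref{resolution}. If $\Lambda$ is empty, take $N=0$. Otherwise $u(x_1(t),t)\to c_1-2>0$.
\end{proof}

\section{Concluding Remarks}

The unknown boundary values enter the proof only through \eqref{balance}. This inequality comes from the transport of $\sqrt{m+1}$, and it holds regardless of how often the boundary switches between inflow and outflow. It gives square integrability in time, which is much weaker than the decay assumed in the Riemann--Hilbert analysis. It is nevertheless enough to follow the Weyl function along the boundary.

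The result is qualitative. We obtain no rate in \eqref{resolution} and no limit for $x_j(t)-c_jt$, and we do not recover the oscillatory corrections found in \cite{BS09} under stronger hypotheses. It remains to decide which conditions on the prescribed data imply those hypotheses. Boundary data that do not decay, such as a time-periodic signal, also lie outside the present argument.

\end{document}
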